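\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\hpi}{\hat\pi}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The Goldman Lie algebra determines the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that two connected, oriented surfaces that are not simply connected, of finite or infinite type, are homeomorphic if and only if their Goldman Lie algebras are abstractly isomorphic. When the fundamental groups are non-abelian, every isomorphism agrees on simple closed curves with a homeomorphism, up to scalars, orientations and central terms.
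\\

Deux surfaces connexes, orient\'ees et non simplement connexes sont hom\'eomorphes si et seulement si leurs alg\`ebres de Lie de Goldman sont isomorphes.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about an algebraic invariant of manifolds is whether the manifold can be recovered from it. The fundamental group does not recover a surface, since every non-compact surface has a free fundamental group. A finer invariant of an oriented surface $\Sigma$ is the \emph{Goldman Lie algebra}, which has as a basis the set $\hpi(\Sigma)$ of free homotopy classes of closed curves. Gadgil~\cite{Ga} proved that a homotopy equivalence of compact surfaces with boundary which respects the Goldman bracket is homotopic to a homeomorphism. Das, Gadgil and Nair~\cite{DGN} extended this to non-compact surfaces, including those of infinite type.

Both theorems begin with a map between the surfaces. Here we remove this hypothesis. We begin with an arbitrary isomorphism of Lie algebras, which need not take curves to curves, and construct a homeomorphism from it.

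Surfaces are connected, oriented, second countable and without boundary. A compact surface with boundary is replaced by its interior, which has the same Lie algebra and determines it up to homeomorphism. Coefficients lie in an integral domain $\Lambda$ of characteristic zero, for instance $\Z$. A simple closed curve $\alpha$ is \emph{essential} if it bounds neither a disc nor a once-punctured disc. For $y\in\Lambda[\hpi(\Sigma)]$, let $i(\alpha,y)$ be the largest geometric intersection number of $\alpha$ with a class occurring in $y$, with $i(\alpha,0)=0$.

\begin{theorem}\label{main}
Let $\Sigma_1$ and $\Sigma_2$ be surfaces, of finite or infinite type, with non-abelian fundamental groups, and let
$$\Phi\co\Lambda[\hpi(\Sigma_1)]\to\Lambda[\hpi(\Sigma_2)]$$
be any isomorphism of Lie algebras over $\Lambda$. Then there is a homeomorphism $f\co\Sigma_1\to\Sigma_2$ with the following property. For each oriented essential simple closed curve $\alpha\subset\Sigma_1$, there are an orientation of $\beta=f(\alpha)$, a sign $\eta$ and a unit $c\in\Lambda$ such that
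\begin{equation}\label{formula}
\Phi(\alpha^n)\equiv\eta\,c^n\beta^n\quad\text{modulo the center, for all }n\in\Z.
\end{equation}
Moreover, $i(\beta,\Phi(y))=i(\alpha,y)$ for all $y\in\Lambda[\hpi(\Sigma_1)]$.
\end{theorem}

\begin{corollary}\label{complete}
Two surfaces that are not simply connected are homeomorphic if and only if their Goldman Lie algebras are isomorphic.
\end{corollary}

The restriction to simple curves in Equation~\ref{formula} is necessary: there are automorphisms taking a figure eight to a sum of two non-central classes (Remark~\ref{exotic}). We return to homotopy equivalences in Remark~\ref{maps}.

It is known that the bracket detects disjointness, simplicity and intersection numbers of curves~\cite{Go,Ch,CG,Wa}. These results use the basis $\hpi(\Sigma)$, which an abstract isomorphism need not respect. The center, which is intrinsic, was computed in~\cite{Et,Ka,Wa}. The closest analogue of Theorem~\ref{main} that we know is the description by March\'e and Simon~\cite{MS} of the automorphisms of $SL_2$-character varieties, which uses valuations on the ring of functions. Like them, we finish with the rigidity of the curve complex, following the strategy of Ivanov~\cite{Iv}.

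To reach the curve complex, we conjugate a Dehn twist by $\Phi$. We first show that the conjugate preserves the characters of finite-dimensional representations. This step is suggested by Goldman's twist flows~\cite{Go} and by the formula of Kawazumi and Kuno~\cite{KK} for the logarithm of a Dehn twist. We then show that a linear automorphism preserving characters takes curves to multiples of curves. This step adapts to division algebras the leading term argument of Higman~\cite{Hi} for units in group rings.

\section{Preliminaries}

In this section $\Sigma$ is a surface with non-abelian fundamental group $\pi$, and $k$ is an algebraically closed field of characteristic zero. We put $\g=k[\hpi(\Sigma)]$ and write $|g|$ for the class of $g\in\pi$.

\subsection{The Goldman bracket}
For closed curves $\alpha$ and $\beta$ in general position, Goldman~\cite{Go} defines
$$[\alpha,\beta]=\sum_{p\in\alpha\cap\beta}\eps_p\,|\alpha*_p\beta|,$$
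where $\eps_p$ is the local intersection sign and $*_p$ is the product of loops at $p$. He proves that this makes $\g$ a Lie algebra. The same formula applies to based loops $\beta$, once $\alpha$ is chosen to miss the base point. By~\cite[\S3.2]{KK}, it gives for each $y\in\g$ a derivation $\sigma_y$ of the group algebra $k[\pi]$ with $|\sigma_y(g)|=[y,|g|]$.

Fix a complete hyperbolic metric on $\Sigma$ by gluing pairs of pants whose cuffs are cusps or geodesics of length one. A class is \emph{peripheral} if it is a power of a loop around a cusp. We count the trivial class as peripheral. Every other class contains a unique closed geodesic. Two classes, possibly equal, \emph{cross} if they have geodesics that meet transversally. Classes that do not cross commute. If $a,b\in\pi$ are hyperbolic and $a$ is primitive, computing with geodesics gives (see~\cite{CG})
\begin{equation}\label{bracket}
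[|a^n|,|b|]=n\sum_h\eps(a,hbh^{-1})\,|a^nhbh^{-1}|.
\end{equation}
The sum is over the double cosets $\langle a\rangle h\langle b\rangle$ for which the axes of $a$ and $hbh^{-1}$ cross, and $\eps$ is the sign of the crossing.

We shall use the following standard fact.
\begin{itemize}
\item[$(*)$] Cut $\Sigma$ along finitely many disjoint simple closed geodesics. A closed geodesic in the interior of one of the pieces is crossed by a closed geodesic in that piece.
\end{itemize}
Indeed, either it crosses itself, or it covers a simple closed curve that is essential in the piece.

\subsection{Centralizers}
The next lemma is a variant of the non-cancellation results of~\cite{CG,Ka,Wa}. We prove it in the form that we need.

\begin{lemma}\label{powers}
Let $x\in\hpi(\Sigma)$ and $y\in\g$. If $[x^n,y]=0$ for all $n\geq1$, then no class occurring in $y$ crosses $x$.
\end{lemma}
\begin{proof}
We may assume that $x$ is a positive power of $|a|$, with $a$ primitive and hyperbolic. Let $a^\pm$ be the fixed points of $a$ and $o$ a point on its axis. As $\pi$ is discrete and torsion-free, the stabilizer of $a^+$ is $\langle a\rangle$, and no element takes $a^+$ to $a^-$.

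Suppose that some class in $y$ crosses $x$. By Equation~\ref{bracket}, $[|a^n|,y]=n\sum_jc_j|a^nb_j|$. This is a non-empty finite sum, the $c_j$ are non-zero, and no two $b_j$ are conjugate by a power of $a$. Two of the $b_j$, say $b$ and $b'$, therefore satisfy $a^nb'=h_n^{-1}a^nb\,h_n$ for infinitely many $n>0$ and suitable $h_n\in\pi$.

The axis of $a^nb$ converges to the geodesic from $b^{-1}a^-$ to $a^+$, so it passes at bounded distance from $o$. By convexity, it has a fundamental segment at bounded distance from the segment $[o,a^no]$. The axis of $a^nb'$ also passes at bounded distance from $o$, so $h_no$ is at bounded distance from the axis of $a^nb$. Multiplying $h_n$ on the left by a power of $a^nb$ and passing to a subsequence, we may assume that $h_n=a^{m_n}u$, with $u$ fixed and $0\leq m_n\leq n$. We may also assume that $n-m_n\to\infty$. For if $n-m_n$ is constant along a subsequence, we can replace $h_n$ by the constant element $(a^nb)^{-1}h_n$ and take $m_n=0$. Now
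$$u\,a^nb'\,u^{-1}=a^{n-m_n}\,b\,a^{m_n}.$$
Applying both sides to $o$ and letting $n\to\infty$ gives $ua^+=a^+$. Hence $h_n\in\langle a\rangle$ and $b'=h_n^{-1}bh_n$, a contradiction.
\end{proof}

For an oriented simple closed geodesic $\alpha$, let $A_\alpha$ be the span of the classes $\alpha^n$, $n\neq0$. Let $C_\alpha$ be the subalgebra spanned by the classes that do not cross $\alpha$. By Lemma~\ref{powers} and $(*)$, the center $Z$ of $\g$ is spanned by the peripheral classes, and the center of $C_\alpha$ is $Z\oplus A_\alpha$.

\subsection{The action of a simple closed curve}
Put $X_n=\alpha^n/n$ for $n\neq0$. As $A_\alpha$ is abelian, the adjoint action makes $\g$ a module over the polynomial ring $\U_\alpha=\Sym(A_\alpha)=k[X_n:n\neq0]$. We identify $A_\alpha$ with the space of Laurent polynomials $w(t)$ without constant term, by $X_n\mapsto t^n$. For a vector of signs $\eps=(\eps_1,\dots,\eps_r)$ and $w\in A_\alpha$, put
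$$w^\eps=\sum_i\eps_iw(t_i),\qquad t^\eps=\prod_it_i^{\eps_i}.$$
These are elements of $O_r=k[t_1^{\pm1},\dots,t_r^{\pm1}]$. If $\eps$ has $p$ positive and $q$ negative entries, let $\p_{p,q}$ be the kernel of the homomorphism $\U_\alpha\to O_r$ given by $w\mapsto w^\eps$. It is a prime ideal. The quotient $\U_\alpha/\p_{p,q}$ has transcendence degree $p+q$, since the Jacobian of $X_1^\eps,\dots,X_r^\eps$ is a non-zero multiple of a Vandermonde determinant.

A class has \emph{type} $(p,q)$ if it crosses $\alpha$ positively $p$ times and negatively $q$ times. Let $T$ be the automorphism of $\g$ induced by the Dehn twist about $\alpha$ that inserts $\alpha^{\pm1}$ at a crossing of sign $\pm1$. The proof of the next lemma is a version of the normal form arguments of Chas~\cite{Ch}.

\begin{lemma}\label{module}
\begin{enumerate}
\item Let $x$ be a class whose crossings with $\alpha$ have signs $\eps=(\eps_1,\dots,\eps_r)$. There is a linear map $J\co O_r\to\g$ such that $J((t^\eps)^j)=T^jx$ for all $j\in\Z$, and $J(w^\eps P)=[w,J(P)]$ for all $w\in A_\alpha$ and $P\in O_r$.
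\item For $y\in\g$, the annihilator $\Ann(y)\subset\U_\alpha$ is the intersection of the ideals $\p_{p,q}$ over the types of the classes occurring in $y$.
\item The subalgebra $C_\alpha$ is the centralizer of $\alpha$. It is also the union of the finite-dimensional $T$-invariant subspaces of $\g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Classes with $r=0$ are fixed by $T$ and commute with $A_\alpha$, so consider $x=|g|$ with $r>0$. The lifts of $\alpha$ to the hyperbolic plane correspond to the edges of a dual tree. Those crossed by the axis of $g$ form a line $(\ell_i)_{i\in\Z}$ in this tree, with $g\ell_i=\ell_{i+r}$. We call the $\pi$-orbit of the pair $(g,\ell_1)$ a \emph{marked class}. Let $a_i\in\pi$ be the representative of $\alpha$ with axis $\ell_i$. For $(n_1,\dots,n_r)\in\Z^r$, put $h_i=a_1^{n_1}\cdots a_i^{n_i}$ and define
$$t_1^{n_1}\cdots t_r^{n_r}\cdot(g,\ell_1)=(h_rg,\ell_1).$$
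This operation inserts $\alpha^{n_i}$ at the $i$th crossing.

The lifts $\ell_0,h_1\ell_1,\dots,h_r\ell_r,h_r\ell_{r+1}$ form a path without backtracking, because $h_{i-1}^{-1}$ takes three consecutive terms to $\ell_{i-1},\ell_i,a_i^{n_i}\ell_{i+1}$. The element $h_rg$ takes the first two terms to the last two. So these are consecutive lifts crossed by the axis of $h_rg$. The signs are unchanged, and $a_i$ is replaced by $h_{i-1}a_ih_{i-1}^{-1}$. Substituting this in the definition shows that we have an action of $\Z^r$ on the marked classes with sign vector $\eps$.

The action is free. An element of $\pi$ taking $(g,\ell_1)$ to $(h_rg,\ell_1)$ preserves both $\ell_0$ and $\ell_1$, so it is trivial. Then $h_i\ell_{i+1}=\ell_{i+1}$ for $1\leq i\leq r$, which gives successively $n_1=0,\dots,n_r=0$.

Equation~\ref{bracket} reads $[X_n,x]=\sum_i\eps_i|a_i^ng|$. So (1) holds if $J(P)$ is obtained from $P\cdot(g,\ell_1)$ by forgetting the markings.

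Let $M_{p,q}$ be the span of the marked classes of type $(p,q)$, with $w$ acting by $w^\eps$ on those with sign vector $\eps$. It is a direct sum of copies of $O_r$, so each of its non-zero elements has annihilator $\p_{p,q}$. The shift $(g,\ell_1)\mapsto(g,\ell_2)$ generates an action of $\Z/r$. It permutes the $t_i$ and the $\eps_i$ cyclically, so it commutes with $\U_\alpha$. The span of the unmarked classes of type $(p,q)$ is the module of coinvariants of this action. In characteristic zero this is isomorphic to the submodule of invariants, and (2) follows.

Since $X_1\notin\p_{p,q}$ for $p+q>0$, the centralizer of $\alpha$ is $C_\alpha$. Finally, the action of $\Z^r$ is free and a class has finitely many markings, so every class crossing $\alpha$ has an infinite $T$-orbit. This gives (3).
\end{proof}

\subsection{Characters}
Let $E$ be a field containing $k$. An $E$-valued \emph{character of degree $N$} is a function $\chi\co\pi\to E$ that is the trace of an $N$-dimensional representation $\rho$ over the algebraic closure of $E$. It is \emph{irreducible} if $\rho$ is, or equivalently if it is not a sum of two characters over the algebraic closure. It is \emph{realizable} over an extension $E'$ of $E$ if it is the trace of a representation over $E'$. We extend class functions linearly to $\g$, and then multiplicatively to the symmetric algebra $\Sym(\g)$. Automorphisms and derivations of $\g$ are extended to $\Sym(\g)$ as usual.

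The trace of an $N$-dimensional representation over any commutative ring satisfies $\chi(1)=N$ and the Frobenius identities
$$\sum_{\omega\in S_{N+1}}\operatorname{sgn}(\omega)\prod_{(i_1\dots i_l)\text{ a cycle of }\omega}\chi(g_{i_1}\cdots g_{i_l})=0,\qquad g_1,\dots,g_{N+1}\in\pi.$$
Conversely, a class function with values in a field of characteristic zero that satisfies these equations is a character of degree $N$~\cite[Theorem 1]{Ta}. We write the equations as $\chi(P)=0$ for $P\in\mathcal F_N$, where $\mathcal F_N\subset\Sym(\g)$.

If $\chi$ is irreducible, the $E$-span of $\rho(\pi)$ is a central simple $E$-algebra $D_\chi$ of degree $N$, with reduced trace given by $\chi$. The character is realizable over $E'$ exactly when $E'$ splits $D_\chi$. We use the basic theory of central simple algebras as in~\cite{Pi}. In particular, such an algebra of degree $N$ is a division algebra if and only if it has no splitting field of degree less than $N$. An extension of degree $N$ splits it if and only if the extension embeds in it.

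\section{Proof of Theorem~\ref{main}}

Let $k$ be an algebraically closed field containing $\Lambda$, and extend $\Phi$ to an isomorphism $\g_1\to\g_2$, where $\g_i=k[\hpi(\Sigma_i)]$. Let $Z_i$ be the center of $\g_i$. Fix an oriented simple closed geodesic $\alpha\subset\Sigma_1$, if there is one, with Dehn twist $T$. Put
$$\tau=\Phi T\Phi^{-1}\co\g_2\to\g_2.$$
From now on $\pi$ denotes the fundamental group of $\Sigma_2$.

\subsection{The conjugated twist preserves characters}
We first show that, as seen by suitable functionals, $T$ is a polynomial in an inner derivation.

\begin{lemma}\label{interp}
Let $\xi\co\g_1\to k$ be linear, and suppose that $V=\{v\in A_\alpha:\xi\circ\ad_v=0\}$ has finite codimension in $A_\alpha$. Given $P\in\Sym(\g_1)$ and $j=\pm1$, there are $w\in A_\alpha$ and $\Theta\in k[X]$ such that $\xi(T^jP)=\xi(\Theta(\ad_w)P)$.
\end{lemma}
\begin{proof}
Let $x_1\cdots x_l$ be a product of classes occurring in $P$, and let $\eps$ be the concatenation of their sign vectors, of length $r$. Multiplying the maps of Lemma~\ref{module}(1) gives a linear map $J\co O_r\to\Sym(\g_1)$. It takes $1$ to $x_1\cdots x_l$ and $(t^\eps)^j$ to $T^j(x_1\cdots x_l)$, and it intertwines multiplication by $w^\eps$ with $\ad_w$. By the Leibniz rule, $\xi\circ\ad_v$ vanishes on $\Sym(\g_1)$ for $v\in V$. So $\xi\circ J$ vanishes on the ideal $I_\eps=(v^\eps:v\in V)$ of $O_r$. It therefore suffices to find $w$ and $\Theta$ such that
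\begin{equation}\label{cong}
(t^\eps)^j\equiv\Theta(w^\eps)\pmod{I_\eps}
\end{equation}
for each of finitely many given vectors $\eps$.

By a \emph{distribution} we mean a functional on $k[t^{\pm1}]$ that is a finite linear combination of values of derivatives at points of $k^*$. Such an expression is unique. The distributions vanishing on $V$ form a finite-dimensional space. Hence there are a finite set $\Omega\subset k^*$ and $m\geq1$ such that they involve only derivatives of order less than $m$ at points of $\Omega$. By linear duality we have the following.
\begin{itemize}
\item[$(\dagger)$] Let power series $\varphi_s\in k[[t-s]]$ be given at finitely many points $s\in k^*$, with $\varphi_s$ divisible by $(t-s)^m$ whenever $s\in\Omega$. Then, to any prescribed finite order, some $v\in V$ agrees with all the $\varphi_s$.
\end{itemize}

Let $z\in(k^*)^r$ be a zero of one of the ideals $I_\eps$. The divisor $d=\sum_i\eps_i[z_i]$ defines a distribution vanishing on $V$, so after cancellation it is supported in $\Omega$. Since $r$ is bounded, only finitely many divisors $d=\sum_{s\in\Omega}d_s[s]$ arise in this way. Choose $c_s\in k$, for $s\in\Omega$, so that the numbers $\lambda_d=\sum d_sc_s$ are distinct for these divisors, and put $\mu_d=\prod s^{d_s}$. Choose $w\in t\,k[t]\subset A_\alpha$ with
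$$w(t)\equiv c_s+\log(t/s)\pmod{(t-s)^m}\qquad\text{for all }s\in\Omega.$$
Then $w^\eps(z)=\lambda_d$ and $t^\eps(z)=\mu_d$. By the Nullstellensatz, there is $e\geq1$ such that $\prod_d(w^\eps-\lambda_d)^e\in I_\eps$ for each of the given $\eps$. Choose $\Theta$ with
$$\Theta(X)\equiv\mu_d^j\exp\bigl(j(X-\lambda_d)\bigr)\pmod{(X-\lambda_d)^e}\qquad\text{for all }d.$$

It is enough to check Equation~\ref{cong} in the completed local ring $\hat O$ at each zero $z$ of $I_\eps$. Apply $(\dagger)$ to the series $\varphi_s=w(t)-w(s)-\log(t/s)$, for $s\in\{z_1,\dots,z_r\}$. It shows that
$$\sum_i\eps_i\varphi_{z_i}(t_i)=w^\eps-\lambda_d-\log(t^\eps/\mu_d)$$
is a limit of elements $v^\eps$ with $v\in V$. Ideals of $\hat O$ are closed, so this element lies in $I_\eps\hat O$. Hence $(t^\eps)^j\equiv\mu_d^j\exp(j(w^\eps-\lambda_d))$ modulo $I_\eps\hat O$. Since also $(w^\eps-\lambda_d)^e\in I_\eps\hat O$, Equation~\ref{cong} follows.
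\end{proof}

\begin{lemma}\label{codim}
If $\chi=\tr\rho$ is a $k$-valued character of $\pi$, then $\xi=\chi\circ\Phi$ satisfies the hypothesis of Lemma~\ref{interp}.
\end{lemma}
\begin{proof}
Let $S\subset\Sigma_2$ be a connected finite union of pairs of pants containing the geodesics of the classes occurring in $\Phi(\alpha)$. Let $x$ be a closed geodesic missing the interior of $S$. Its powers commute with $\Phi(\alpha)$, and hence, by Lemma~\ref{module}(3), with all of $\Phi(A_\alpha)$. By Lemma~\ref{powers}, a non-peripheral class occurring in an element of $\Phi(A_\alpha)$ crosses no such $x$. In particular it does not cross $\partial S$, and by $(*)$ it lies in $S$. Thus $\Phi(A_\alpha)\subset Z_2+|k[\Gamma]|$, where $\Gamma=\pi_1(S)$ is finitely generated.

For $x\in\g_2$ and $y\in k[\Gamma]$ we have $\chi([x,|y|])=\tr\rho(\sigma_x(y))$. By the Leibniz rule, the restriction of $\rho\circ\sigma_x$ to $k[\Gamma]$ is determined linearly by its values on generators of $\Gamma$. So, as $x$ varies, the functionals $y\mapsto\chi([x,|y|])$ span a finite-dimensional space. Their common kernel has finite codimension, and the lemma follows.
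\end{proof}

\begin{lemma}\label{chars}
Let $\chi$ be a character of $\pi$ of degree $N$, with values in any field containing $k$. Then $\chi\circ\tau$ and $\chi\circ\tau^{-1}$ are characters of degree $N$.
\end{lemma}
\begin{proof}
As $k$ was an arbitrary algebraically closed field containing $\Lambda$, we may enlarge it and assume that $\chi=\tr\rho$ is $k$-valued. For $y\in\g_2$, the map $\rho\circ\exp(s\sigma_y)$ is a representation over $k[[s]]$ with trace $\chi\circ\exp(s\ad_y)$. Hence $\chi(\ad_y^lP)=0$ for all $P\in\mathcal F_N$ and $l\geq0$. By Lemmas~\ref{interp} and~\ref{codim}, for $P\in\mathcal F_N$ and $j=\pm1$ there are $w$ and $\Theta$ with
$$\chi(\tau^jP)=(\chi\circ\Phi)(T^j\Phi^{-1}P)=\chi\bigl(\Theta(\ad_{\Phi(w)})P\bigr)=0.\qedhere$$
\end{proof}

\subsection{The conjugated twist permutes curves}
In this subsection we use only that $\tau$ is a linear automorphism satisfying Lemma~\ref{chars}. Write $F\chi=\chi\circ\tau$. The map $F$ is an additive bijection on characters, so it preserves irreducibility. We show next that it also preserves realizability.

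\begin{lemma}\label{deform}
Let $\rho$ be an absolutely irreducible representation of $\pi$ on $U=E^N$, with $N\geq2$. There is a representation $\rho_s\co\pi\to GL_{N+1}(E[[s]])$ that is absolutely irreducible over $E((s))$ and satisfies $\tr\rho_s\equiv\tr\rho+1\pmod s$.
\end{lemma}
\begin{proof}
Either $\pi$ is free of rank at least two and $H^2(\pi,Y)=0$ for all modules $Y$, or $\Sigma_2$ is closed and $H^2(\pi,Y)$ is the space of coinvariants of $Y$. In both cases an Euler characteristic count shows that $H^1(\pi,U)$ and $H^1(\pi,U^*)$ have dimension at least $N$.

Choose a non-split extension $0\to U\to M\to E\to0$. Over any extension field, $U$ is the only proper non-zero submodule of $M$, and the endomorphisms of $M$ are scalars. As $\mathfrak{sl}(M)$ is self-dual, $H^2(\pi,\mathfrak{sl}(M))=0$. This group contains the obstructions to extending deformations with fixed determinant. So every class in $H^1(\pi,\mathfrak{sl}(M))$ is tangent to a deformation $\rho_s$ of $M$ over $E[[s]]$.

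The stabilizer $\mathfrak b\subset\mathfrak{sl}(M)$ of $U$ has a submodule $U$ with quotient $\End(U)$, so $\dim H^2(\pi,\mathfrak b)\leq1$. Also $\mathfrak{sl}(M)/\mathfrak b=U^*$. By the long exact sequence, we can choose the tangent class to have non-zero image in $H^1(\pi,U^*)$. With respect to a linear splitting $M=U\oplus E$, this means that
$$\rho_s=\begin{pmatrix}\rho_{11}&\rho_{12}\\ \rho_{21}&\rho_{22}\end{pmatrix},\qquad\rho_{21}\equiv s\zeta\pmod{s^2},$$
where $\zeta\co\pi\to U^*$ is not of the form $\varphi\rho-\varphi$ for a row vector $\varphi$, even over an extension of $E$.

Suppose that $\rho_s$ has a proper non-zero invariant subspace over a finite extension of $E((s))$. The integral vectors of this subspace reduce to $U$ modulo the maximal ideal. So the subspace is the graph of a row vector $\varphi$ of positive valuation, and
$$\rho_{21}=\varphi\rho_{11}-\rho_{22}\varphi+\varphi\rho_{12}\varphi.$$
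If $\varphi$ has smaller valuation than $s$, the leading term of this equation gives a non-zero invariant vector in $U^*$, which is impossible. Otherwise, dividing by $s$ and reducing shows that $\zeta$ has the excluded form.
\end{proof}

\begin{lemma}\label{rational}
An irreducible $E$-valued character $\chi$ of $\pi$ is realizable over $E$ if and only if $F\chi$ is.
\end{lemma}
\begin{proof}
By symmetry it suffices to prove one implication, and we may assume that the degree $N$ is at least two. Suppose that $\chi=\tr\rho$ over $E$, and take $\rho_s$ from Lemma~\ref{deform}. Then $\theta=F(\tr\rho_s)$ is an irreducible character of degree $N+1$ with values in $E[[s]]$. Modulo $s$ it equals $F\chi+\lambda$, where $\lambda=F1$ has degree one.

By the Chinese remainder theorem, some $a\in E[\pi]$ has image $0$ in $D_{F\chi}$ and satisfies $\lambda(a)=1$. By Newton's identities, the reduced characteristic polynomial of $a$ in the $E((s))$-algebra $D_\theta$ has coefficients in $E[[s]]$ and reduces to $X^N(X-1)$. By Hensel's lemma it has a simple root in $E[[s]]$. So $D_\theta$ contains an idempotent of rank one, and is split.

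Thus $\theta$ is the trace of an absolutely irreducible representation over $E((s))$. As its traces are integral and the trace form is non-degenerate, the $E[[s]]$-span of its image is finitely generated. So the representation preserves a lattice. Reducing modulo $s$ gives a representation over $E$ with character $F\chi+\lambda$. Removing the summand $\lambda$ from its semisimplification realizes $F\chi$.
\end{proof}

We apply this to characters induced from finite covers. If $K\leq\pi$ has finite index, then $K^{ab}$ is free abelian. Write $[g]_K$ for the image of $g\in K$ in $K^{ab}$, regarded as a monomial in the Laurent polynomial ring $k[K^{ab}]$. Let $\chi_K$ be the character of $\pi$ induced from $g\mapsto[g]_K$, so that
\begin{equation}\label{induced}
\chi_K(g)=\sum_{hK\,:\;h^{-1}gh\in K}[h^{-1}gh]_K.
\end{equation}

Let $H$ be a normal subgroup of $\pi$ such that $Q=\pi/H$ is a finite $2$-group, of order $N$. Put $G=\pi/[H,H]$ and $R=k[H^{ab}]\subset k[G]$. The ring $R$ is a unique factorization domain whose units are the non-zero scalar multiples of monomials. Let $L$ be its field of fractions, and let $E=L^Q$. The cellular chain complex of the cover shows that $H^{ab}\otimes\Q$ contains the regular representation of $Q$, so $Q$ acts faithfully on $L$. Therefore the crossed product
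$$D=L\otimes_Rk[G]=\bigoplus_{gH\in Q}Lg$$
is central simple of degree $N$ over $E$. It is spanned over $E$ by $G$, and its reduced trace is given by $\chi_H$. So $\chi_H$ is irreducible and $D=D_{\chi_H}$.

We claim that $D$ is a division algebra. Every non-trivial subgroup $G_0$ of $G$ has a non-zero homomorphism to $\Z$. This is clear if $G_0\subset H^{ab}$. Otherwise let $K/H$ be its image in $Q$, and lift a surjection $K\to K/H\to\Z/2$ to a homomorphism $K^{ab}\to\Z$. By Higman~\cite{Hi}, the group algebra of a group with this property has no zero divisors. So $D$, which is a central localization of $k[G]$ and is finite-dimensional over $E$, is a division algebra.

\begin{lemma}\label{units}
Let $u\in D^*$, and suppose that the reduced characteristic polynomials of $u$ and $u^{-1}$ have coefficients in $R$. Then there are $c\in k^*$ and $g\in\pi$ such that the reduced characteristic polynomial of $u^N$ is
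$$\prod_{hH\in Q}\bigl(X-c\,[h^{-1}g^Nh]_H\bigr).$$
\end{lemma}
\begin{proof}
For $H\leq K\leq\pi$, let $D_K=\bigoplus_{gH\subset K}Lg$. This is a division algebra with center $L^K$. Choose $K$ minimal such that $D_K$ contains an element with the same minimal polynomial over $E$ as $u$. We may assume that this element is $u$.

The domain $k[K/[H,H]]$ is graded by $K^{ab}$. Write this group additively for the moment, and give it a translation-invariant total order. Every element of $D_K$ has the form $y/z$, with $y$ in this domain and $0\neq z\in R^K$. So the highest and lowest degrees extend to homomorphisms $d_+,d_-\co D_K^*\to K^{ab}$, which satisfy the usual inequalities for sums.

Let $P=X^m+c_1X^{m-1}+\dots+c_m$ be the minimal polynomial of $u$ over $L^K$. Its roots and their inverses are integral over $R$. So all $c_i$ lie in $R$, and $c_m$ is a unit of $R$, hence homogeneous. Wedderburn's factorization theorem~\cite[Theorem 16.9]{La} states that $P=(X-u_1)\cdots(X-u_m)$ for some conjugates $u_i$ of $u$ in $D_K$. As $d_\pm(u_i)=d_\pm(u)$, we get
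$$m\,d_+(u)=d_+(c_m)=d_-(c_m)=m\,d_-(u).$$
Put $d=d_+(u)=d_-(u)$. The factorization also gives $i\,d\leq d_-(c_i)\leq d_+(c_i)\leq i\,d$ whenever $c_i\neq0$. So $c_i$ is homogeneous of degree $i\,d$.

Write $u=y/z$ as above. Let $y_+$ and $z_+$ be the homogeneous components of highest degree. Then $z_+\in R^K$, and we put $u_+=y_+/z_+$. The component of degree $m\,d_+(y)$ of the equation $z^mP(u)=0$ gives $P(u_+)=0$. So $u_+$ has the same minimal polynomial over $E$ as $u$. Now $y_+$ is supported in a single coset $g[K,K]$. The minimality of $K$ forces $K=\langle g\rangle[K,K]H$. As $K/H$ is a $2$-group, it is then generated by $g$. Hence $[K,K]\subset H$, and $u_+=bg$ with $b\in L^*$.

It follows that $u_+^N=\nu(b)g^N\in L$, where $\nu(b)=\prod_{j=0}^{N-1}g^jbg^{-j}$. This element and its inverse are integral over $R$, so $\nu(b)$ is a unit of $R$. Thus the exponents in the prime factorization of $b$ add up to zero along each $\langle g\rangle$-orbit of primes. So $b$ is the product of a unit $b_0$ of $R$ and of elements $(g^j\varpi g^{-j}/\varpi)^{\pm1}$ with $\varpi$ prime. The latter lie in the kernel of $\nu$, so $u_+^N=(b_0g)^N$. Since $b_0g$ is a scalar multiple of an element of $G$, the lemma follows.
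\end{proof}

\begin{lemma}\label{monomial}
For each $\gamma\in\pi$ there is $\delta\in\pi$ such that $\tau|\gamma^n|$ is a non-zero multiple of $|\delta^n|$ for all $n\geq1$.
\end{lemma}
\begin{proof}
Let $H$ be as above. By Lemma~\ref{rational}, applied over extensions of $E$, the algebras $D$ and $D'=D_{F\chi_H}$ have the same splitting fields. So $D'$ is a division algebra, and a maximal subfield of $D'$ containing the image of $\gamma$ embeds in $D$. Let $u\in D$ be the resulting image of $\gamma$. For every $n\in\Z$, the reduced trace of $u^n$ is $\chi_H(\tau|\gamma^n|)$, which lies in $R$. By Newton's identities, Lemma~\ref{units} applies to $u$. Let $c$ and $g$ be as in that lemma.

We claim the following. \emph{If the classes occurring in $\tau|\gamma^n|$ are pairwise non-conjugate in $Q$, then each of them is conjugate in $Q$ to $g^n$.}

Let $|\delta|$ be one of these classes, and put $K=\langle\delta\rangle H$. Then $[K,K]\subset H$. The homomorphism $R\to k[K^{ab}]$ takes $\chi_H$ to the character induced from the restriction of $[\,\cdot\,]_K$ to $H$, which has $\chi_K$ as a summand. Since $F$ commutes with this homomorphism and is additive, $F\chi_K$ is a summand of the image of $F\chi_H$. So each eigenvalue $\mu$ of $\gamma$ in a representation with character $F\chi_K$ satisfies $\mu^N=c\,[g_1^N]_K$, for some conjugate $g_1$ of $g$. Thus $\chi_K(\tau|\gamma^n|)=\sum\mu^n$ is a linear combination of monomials $[g_1^N]_K^{n/N}$ in $k[K^{ab}\otimes\Q]$.

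On the other hand, by Equation~\ref{induced}, the monomial $[\delta]_K$ has a positive integer coefficient in $\chi_K(\delta)$. It does not occur in $\chi_K(\delta')$ unless $\delta'$ is conjugate to $\delta$ in $Q$. So it occurs in $\chi_K(\tau|\gamma^n|)$. We conclude that
\begin{equation}\label{root}
[g_1^{nN}]_K=[\delta^N]_K
\end{equation}
for some conjugate $g_1$ of $g$.

Choose a chain $\pi=K_0>K_1>\dots>K_l=K$ with successive indices two. Suppose that $g_1^n\in K_j$. As $K_j^{ab}$ is torsion-free, the image of Equation~\ref{root} in this group shows that $g_1^n\in\delta[K_j,K_j]$. If $j<l$, this coset lies in $K_{j+1}$. By induction, $g_1^n\in\delta[K,K]\subset\delta H$, which proves the claim.

Non-conjugate elements of $\pi$ remain non-conjugate in some finite $2$-group quotient. This is~\cite[Proposition I.4.8]{LS} for free groups (in infinite rank, first retract onto a finitely generated free factor), and is due to Paris~\cite{Pa} for closed surfaces. Given $n$, consider the finite set consisting of the classes in $\tau|\gamma|$, their $n$th powers, and the classes in $\tau|\gamma^n|$. Choose $H$ so that distinct members of this set are non-conjugate in $Q$. By the claim, the non-zero elements $\tau|\gamma|$ and $\tau|\gamma^n|$ each involve a single class, say $|\delta|$ and $|\delta_n|$. Both $\delta^n$ and $\delta_n$ are conjugate to $g^n$ in $Q$, so $|\delta_n|=|\delta^n|$.
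\end{proof}

\subsection{Construction of the homeomorphism}

\begin{lemma}\label{bijection}
There is a bijection $\alpha\mapsto\beta$ between the unoriented simple closed geodesics of $\Sigma_1$ and those of $\Sigma_2$ such that $\Phi(Z_1\oplus A_\alpha)=Z_2\oplus A_\beta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{monomial}, $\tau$ induces a permutation of $\hpi(\Sigma_2)$ that commutes with positive powers. Let $Y$ be the union of its finite orbits, which is closed under positive powers. The span of $Y$ is the union of the finite-dimensional $\tau$-invariant subspaces. By Lemma~\ref{module}(3), it equals $\Phi(C_\alpha)$.

As $\alpha$ is not central, some non-peripheral class $x\in Y$ occurs in $\Phi(\alpha)$. As $\Phi(\alpha)$ commutes with $Y$, Lemma~\ref{powers} shows that $x$ crosses no class of $Y$. In particular $x$ does not cross itself, so it is a power of a simple closed geodesic $\beta$. Moreover $\Phi(C_\alpha)\subset C_\beta$.

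The same argument for $\Phi^{-1}$ gives a simple closed geodesic $\alpha'$ with $C_\alpha\subset\Phi^{-1}(C_\beta)\subset C_{\alpha'}$. By $(*)$, $\alpha'=\alpha$ up to orientation. So $\Phi(C_\alpha)=C_\beta$. Since $C_\alpha$ determines $\alpha$ up to orientation, and the roles of the surfaces are symmetric, this equation defines a bijection. Taking centers completes the proof.
\end{proof}

\begin{lemma}\label{numbers}
If $\beta$ corresponds to $\alpha$, then $i(\beta,\Phi(y))=i(\alpha,y)$ for all $y\in\g_1$, and Equation~\ref{formula} holds for one of the orientations of $\beta$.
\end{lemma}
\begin{proof}
Orient $\beta$ arbitrarily. Modulo centers, $\Phi$ induces a linear isomorphism $\phi\co A_\alpha\to A_\beta$. It extends to an isomorphism $\U_\alpha\to\U_\beta$ with $\phi(\Ann(y))=\Ann(\Phi(y))$. By Lemma~\ref{module}(2), for $y\neq0$ the number $i(\alpha,y)$ is the largest transcendence degree of $\U_\alpha/\p$ over the primes $\p\supset\Ann(y)$. This gives the first assertion.

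There is a class $x$ of type $(1,1)$. To see this, take an edge of the tree dual to $\alpha$, and elements $a$ and $b$ which fix one endpoint each, these endpoints being different, but do not fix the edge. Then $x=|ab|$ has this type. Now $\Ann(\Phi(x))=\phi(\p_{1,1})$ is prime and is a finite intersection of ideals $\p_{p,q}$. So it equals one of them, and $p+q=2$. Elements of $\p_{1,1}$ have no constant term, as is seen by setting $t_1=t_2$, and $\phi$ preserves constant terms. But
$$(X_1^2\mp X_2)(X_{-1}^2\mp X_{-2})-4$$
lies in $\p_{2,0}$ for the upper signs and in $\p_{0,2}$ for the lower signs. Hence $\phi(\p_{1,1})=\p_{1,1}$.

The elements $t_1^n-t_2^n$ generate the field $k(t_1,t_2)$. So $\phi$ induces an automorphism $t_i\mapsto s_i$ of this field, with
$$s_1^n-s_2^n=w_n(t_1)-w_n(t_2)\in O_2,\qquad\text{where }w_n=\phi(X_n).$$
The identity
$$(s_1-s_2)s_1^n=(s_1^{n+1}-s_2^{n+1})-s_2(s_1^n-s_2^n)$$
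shows that the powers $s_1^n$, $n\in\Z$, have a common denominator in $O_2$. By unique factorization $s_1$ is a unit of $O_2$, and likewise so is $s_2$. Both are therefore scalar multiples of monomials.

It follows that $w_1(t_1)-w_1(t_2)=s_1-s_2$ has at most two terms, so $w_1=ct^m$. Thus $(s_1,s_2)$ is $(ct_1^m,ct_2^m)$ or $(-ct_2^m,-ct_1^m)$, and $m=\pm1$ because the $s_i$ generate the field. Accordingly, either $w_n=c^nt^{mn}$ for all $n\neq0$, or $w_n=-(-c)^nt^{mn}$ for all $n\neq0$. Changing the sign of $c$ and the orientation of $\beta$ if necessary, we obtain Equation~\ref{formula} with $c\in k^*$. Finally, $\eta c^{\pm1}$ is a coefficient of $\Phi(\alpha^{\pm1})$, so $c$ is a unit of $\Lambda$.
\end{proof}

We apply Lemma~\ref{numbers} with $y$ a second simple closed geodesic. It shows that the bijection of Lemma~\ref{bijection} preserves geometric intersection numbers. In particular, it is an isomorphism of curve complexes. It remains to see that it is induced by a homeomorphism.

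If either surface has infinite type, every isomorphism of the curve complexes is induced by a homeomorphism~\cite[Theorem 1.3]{BDR}; see also~\cite{HMV}. If there are no essential simple closed curves, both surfaces are thrice-punctured spheres.

In the remaining cases, write $\Sigma_{g,n}$ for the surface of genus $g$ with $n$ punctures. By~\cite[Lemma 2.1]{Lu}, the curve complex determines the surface, except for the pairs $\{\Sigma_{1,1},\Sigma_{0,4}\}$, $\{\Sigma_{1,2},\Sigma_{0,5}\}$ and $\{\Sigma_{2,0},\Sigma_{0,6}\}$. These pairs cannot occur here, since a surface has positive genus exactly when it contains two curves with intersection number one. So we may identify $\Sigma_1$ with $\Sigma_2$.

By the theorem of Ivanov, Korkmaz and Luo~\cite{Iv,Ko,Lu}, if $3g+n\geq5$ then every automorphism of the curve complex that preserves the set of separating curves is induced by a homeomorphism. Our bijection preserves this set, since a curve is non-separating exactly when it has intersection number one with some curve. For $\Sigma_{1,1}$ and $\Sigma_{0,4}$, every bijection preserving intersection numbers is induced by a homeomorphism~\cite[Lemma 3.1]{Lu}. Theorem~\ref{main} follows.\qed

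\section{Consequences and examples}

\begin{proof}[Proof of Corollary~\ref{complete}]
A homeomorphism $f$ gives the isomorphism $f_*$ or $-f_*$, according as it preserves or reverses orientation. For the converse, by Theorem~\ref{main} we need only recognize the annulus and the torus, and we may work over $k$. The annulus is the only surface under consideration whose Lie algebra is abelian.

For the torus, the Lie algebra is $k[x^{\pm1},y^{\pm1}]$, with bracket $xy$ times the Jacobian. Its center is one-dimensional. Two elements commute exactly when they are algebraically dependent, so each non-central element has an abelian centralizer. In contrast, the thrice-punctured sphere has an infinite-dimensional center. Every other surface with non-abelian fundamental group contains a simple closed geodesic $\alpha$. Its centralizer $C_\alpha$ contains a non-simple geodesic, and so is non-abelian by Lemma~\ref{powers}.
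\end{proof}

\begin{remark}\label{exotic}
The signs, scalars and orientations in Equation~\ref{formula} all occur. Indeed, $-f_*$ is an isomorphism when $f$ reverses orientation. Reversing all curves is an automorphism, and so is multiplying each class by its value under a homomorphism $\pi_1(\Sigma)\to\Lambda^*$.

Nothing like Equation~\ref{formula} holds for all curves. Let $\Lambda=\Q$, and let $\Sigma$ have genus at least two. By Equation~\ref{bracket}, the non-trivial classes span a direct factor $\g_0$ of the Lie algebra. Turaev's cobracket $\Delta\co\g_0\to\g_0\otimes\g_0$ splits a curve at its double points, and satisfies $\Delta[x,y]=x\cdot\Delta y-y\cdot\Delta x$~\cite{Tu}. Let $\xi\co\g_0\to\Q$ be $1$ on null-homologous classes and $0$ on the other classes. It vanishes on brackets, since curves with opposite homology classes have algebraic intersection number zero.

Hence $\partial=(\xi\otimes1)\Delta$ is a derivation. It lowers the number of double points, so it is locally nilpotent and $\exp\partial$ is an automorphism. Let $x$ be a figure eight, with one lobe bounding a one-holed torus and the other lobe a non-separating curve $y$ outside that torus. Then $(\exp\partial)(x)=x\pm y$.
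\end{remark}

\begin{remark}\label{maps}
Suppose that $\Phi=h_*$ for a homotopy equivalence $h$. Then $h$ is homotopic to a homeomorphism, as proved in~\cite{Ga,DGN}. In finite type this needs only the equality $\Phi(Z_1)=Z_2$, which gives the peripheral structure, and Nielsen's theorem, exactly as in~\cite{Ga}.

In infinite type it can be read off from Theorem~\ref{main}. The outer automorphism $\varphi=f_*^{-1}h_*$ fixes each essential simple class up to inversion, and permutes the loops around punctures. Modulo $2$, each such loop is homologous to a sum of two essential simple curves, and distinct punctures are not homologous. So $\varphi$ fixes all simple classes up to inversion. The traces of simple closed curves determine an $SL_2$-character. Hence a lift $\rho$ to $SL_2(\mathbb R)$ of the holonomy of $\Sigma_1$ is conjugate in $GL_2(\mathbb R)$ to $\rho\circ\varphi$. So $\varphi$ is induced by an isometry, and $h$ is homotopic to the composition of this isometry with $f$.
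\end{remark}

\begin{thebibliography}{99}

\bibitem{BDR} J. Bavard, S. Dowdall and K. Rafi, \emph{Isomorphisms between big mapping class groups}, Int. Math. Res. Not. (2020); arXiv:1708.08383.

\bibitem{Ch} M. Chas, \emph{Minimal intersection of curves on surfaces}, Geom. Dedicata 144 (2010), 25--60.

\bibitem{CG} M. Chas and S. Gadgil, \emph{The extended Goldman bracket determines intersection numbers for surfaces and orbifolds}, Algebr. Geom. Topol. 16 (2016), 2813--2838.

\bibitem{DGN} S. Das, S. Gadgil and A. K. Nair, \emph{The Goldman bracket characterizes homeomorphisms between non-compact surfaces}, arXiv:2307.02769.

\bibitem{Et} P. Etingof, \emph{Casimirs of the Goldman Lie algebra of a closed surface}, Int. Math. Res. Not. (2006).

\bibitem{Ga} S. Gadgil, \emph{The Goldman bracket characterizes homeomorphisms}, C. R. Math. Acad. Sci. Paris 349 (2011), 1269--1272.

\bibitem{Go} W. M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986), 263--302.

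\bibitem{HMV} J. Hern\'andez Hern\'andez, I. Morales and F. Valdez, \emph{Isomorphisms between curve graphs of infinite-type surfaces are geometric}, Rocky Mountain J. Math. 48 (2018), 1887--1904.

\bibitem{Hi} G. Higman, \emph{The units of group-rings}, Proc. London Math. Soc. 46 (1940), 231--248.

\bibitem{Iv} N. V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Int. Math. Res. Not. (1997), 651--666.

\bibitem{Ka} A. Kabiraj, \emph{Center of the Goldman Lie algebra}, Algebr. Geom. Topol. 16 (2016), 2839--2849.

\bibitem{KK} N. Kawazumi and Y. Kuno, \emph{The logarithms of Dehn twists}, Quantum Topol. 5 (2014), 347--423.

\bibitem{Ko} M. Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999), 85--111.

\bibitem{La} T. Y. Lam, \emph{A first course in noncommutative rings}, second edition, Springer, 2001.

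\bibitem{Lu} F. Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000), 283--298.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{MS} J. March\'e and C.-L. Simon, \emph{Automorphisms of character varieties}, Ann. H. Lebesgue 4 (2021); arXiv:1909.12539.

\bibitem{Pa} L. Paris, \emph{Residual $p$ properties of mapping class groups and surface groups}, Trans. Amer. Math. Soc. 361 (2009), 2487--2507.

\bibitem{Pi} R. S. Pierce, \emph{Associative algebras}, Springer, 1982.

\bibitem{Ta} R. Taylor, \emph{Galois representations associated to Siegel modular forms of low weight}, Duke Math. J. 63 (1991), 281--332.

\bibitem{Tu} V. G. Turaev, \emph{Skein quantization of Poisson algebras of loops on surfaces}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991), 635--704.

\bibitem{Wa} A. Wakuda, \emph{Separability criteria for loops via the Goldman bracket}, arXiv:2511.18503.

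\end{thebibliography}

\end{document}
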